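\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\mean}{\overline{\mathbb{E}}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Ha}{Ha}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem*{thmn}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

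\title{Ordinary primes for modular forms of weight greater than 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every even weight, that the density one conjecture for ordinary primes holds on average over a family of modular forms on cyclic covers of $X_0(2)$. We deduce that there are Hilbert newforms of parallel weights $4$ and $6$ which are ordinary at almost all places above a set of rational primes of lower density arbitrarily close to one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $f=\sum a_nq^n$ be a newform of weight $k\geq 2$, and let $\sigma$ be an embedding of its Hecke field into $\Qbar_p$. One calls $f$ \emph{ordinary} at $\sigma$ if $\sigma(a_p)$ is a unit. If $f$ does not have CM, it is expected to be ordinary at every $\sigma$, for a set of primes $p$ of density one.

For $k\leq 3$, Gee showed that a density one set of primes admit at least one such $\sigma$ (Lemma 3.2 of \cite{gee}). If there is none, then $a_p/p$ is an algebraic integer with bounded conjugates, and each of its finitely many possible values occurs with density zero. For $k\geq4$ the conjugates are unbounded and the argument gives nothing, which is why the proof of the Sato--Tate conjecture in \cite{gee} stops at weight $3$. That conjecture was soon proved in all weights by a route which avoids the question \cite{blght}, but even the existence of infinitely many ordinary primes was still recorded as open in \cite{bcgnt}. Very recently Wang, Yi and Zhang \cite{wyz}, starting from an observation in section 15.5 of \cite{cdt}, proved that the ordinary primes of Ramanujan's $\Delta$ have lower density greater than $1/500$. They did so by bounding the denominators of $\sum \tau(n)q^n/n$ from below.

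There is a natural barrier between results of this kind and the conjecture. A form with CM is ordinary at most half of the time, so an argument which goes beyond density $1/2$ has to use the absence of CM. We know of no such argument in the literature for forms of weight greater than $3$. In this paper we give one, which works in every even weight and gives densities tending to $1$.

We should say at once where we fall short. We do not prove the conjecture for any individual elliptic newform of weight greater than $3$. Our method needs an average over many Galois conjugate forms lying in a one-parameter family, and the family which we use lives on noncongruence subgroups. In weights $4$ and $6$ it gives, through potential automorphy, a theorem about individual Hilbert newforms. In that theorem the density is that of the underlying rational primes, and it is $1-\epsilon$ rather than $1$.

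The family is easy to describe. Let $t=\Delta(2\tau)/\Delta(\tau)$, a Hauptmodul for $\Gamma_0(2)$. Let $k\geq4$ be even, put $d=\lfloor k/4\rfloor$, and let $H=1+O(q)$ be the form of weight $k$ on $\Gamma_0(2)$ which vanishes to order $d$ at the cusp $0$. For $N\geq 3$ we let $S_N$ be the span of the $d\varphi(N)$ cusp forms
$$Ht^{x/N}\in\Z[1/N][[q^{1/N}]],\qquad 0<x<Nd,\quad (x,N)=1.$$
In weight $4$ these are the products $\eta(\tau)^{16-24s}\eta(2\tau)^{24s-8}$ with $s=x/N$. For large $p$ the operator $U_p:\sum c_nq^{n/N}\mapsto\sum c_{np}q^{n/N}$ acts on $S_N$ modulo $p$. Scholl's construction \cite{scholl} attaches to $S_N$ a compatible system $V_N$ of representations of $\Gal(\Qbar/\Q)$, with Hodge--Tate weights $0$ and $k-1$, each of multiplicity $d\varphi(N)$. It is ordinary at $p$ when $d\varphi(N)$ of the eigenvalues of $\Frob_p$ are $p$-adic units, and this is the largest number possible.

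Here is how the argument runs. In section \ref{forms} we show that the cohomology classes of the forms $Ht^s$ satisfy a self-adjoint recurrence in $s$ of order $2d$. Starting from the Hodge filtration at $s=a/N$ and running the recurrence, we obtain a Lagrangian subspace $\Lambda_s\subset\Q^{2d}$ of small height for every fraction $s$ with denominator $N$.

In section \ref{modp} we use the Hasse invariant to construct Lagrangians $C_r\subset\F_p^{2d}$, indexed by residues $r$ modulo $p$, which obey the same recurrence. If ordinarity fails at $a/N$, then $\Lambda_s$ meets $C_s$ modulo $p$ for a long run of $s\in a/N+\Z$. The point is that fractions belonging to different classes $a$ are very often congruent modulo $p$. If ordinarity fails for many $a$, we therefore find many unrelated points of the Lagrangian Grassmannian on a single hyperplane modulo $p$.

In section \ref{galois} we prove that the Galois group of the recurrence is $\Sp_{2d}$. This is the form in which the absence of CM enters. It allows us, in section \ref{determinant}, to build from the $\Lambda_s$ a nonzero integer which is too small to be divisible by all the prime powers that such coincidences would force upon it. Section \ref{potential} contains the potential automorphy argument, and the main theorems are deduced in section \ref{ordinary}.

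Several ingredients are borrowed. Section \ref{determinant} uses the determinant method of Bombieri--Pila and Heath-Brown \cite{bp,hb}, and its zero estimate is a difference analogue of Shidlovsky's lemma. Playing periodicity modulo all primes against exponential growth goes back at least to \cite{pz}. Section \ref{galois} is modelled on Katz's computations of Tannakian groups on $\Gm$ in \cite{katzconv}. Potential automorphy for Scholl representations of cyclic covers was studied by Li, Liu and Long \cite{lll}, and section \ref{potential} follows the same pattern.

We can now state our results. Theorem \ref{main} gives the first of them with a power saving in $N$.

\begin{thmn}
Let $k\geq4$ be even, and let $\epsilon>0$.
\begin{enumerate}
\item For all sufficiently large $N$, the primes $p$ for which $U_p$ has rank at least $(1-\epsilon)d\varphi(N)$ on $S_N$ modulo $p$ have lower density greater than $1-\epsilon$.
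\item For infinitely many $N$, the primes $p$ for which at least $(1-\epsilon)d\varphi(N)$ eigenvalues of $\Frob_p$ on $V_N$ are $p$-adic units have lower density greater than $1-\epsilon$.
\end{enumerate}
\end{thmn}

\begin{thmn}
Let $k=4$ or $6$, and let $\epsilon>0$. There are a totally real field $F'$, a non-CM Hilbert newform $g$ of parallel weight $k$ over $F'$, and a set $\mathcal P$ of rational primes of lower density greater than $1-\epsilon$, with the following property. For every $p\in\mathcal P$ and every prime $v|p$ of $F'$, the number $\sigma(a_v(g))$ is a unit for a proportion at least $1-\epsilon$ of the embeddings $\sigma$ of the Hecke field of $g$ into $\Qbar_p$.
\end{thmn}

\section{Notation and assumptions}
Throughout, $k\geq4$ is even, $d=\lfloor k/4\rfloor$, $N\geq3$ and $m=\varphi(N)$. The letter $a$ denotes an integer with $0<a<N$ and $(a,N)=1$. The prime $p$ is always assumed to be large in terms of $k$ and $N$. Constants implied by $\ll$ and $\asymp$ depend only on $k$, while a term $O(1)$ may depend on both $k$ and $N$. Frobenius elements are geometric. For a bounded function $\psi$ on the primes we write
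$$\mean\,\psi=\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\leq X}\psi(p).$$

We put $\theta=q\,d/dq$, and we write $\CT$ for the constant term of a $q$-expansion. We will use Bol's identity
$$\theta^{k-1}(h|_{2-k}\gamma)=(\theta^{k-1}h)|_k\gamma,$$
which holds for $\gamma\in\SL_2(\R)$ and any holomorphic function $h$ on the upper half plane.

We let $\LG$ be the Grassmannian of Lagrangian subspaces of the standard symplectic space of dimension $2d$, in its Pl\"ucker embedding. It is geometrically integral, of dimension $f=d(d+1)/2$. Let $\mathcal R_J$ be the part of degree $J$ of its homogeneous coordinate ring over $\C$. This is an irreducible representation of $\Sp_{2d}$, and its dimension $\rho_J$ is a polynomial in $J$ of degree $f$.

\section{Modular forms}\label{forms}
\subsection{}
Put
$$T=64t,\qquad P=\theta T/T,\qquad Q=\eta(\tau)^{16}/\eta(2\tau)^8.$$
We recall the standard facts about level $2$. The function $T$ identifies the coarse space of $Y_0(2)$ with $\Gm$ over $\Z[1/2]$. The forms $P$ and $Q$ have weights $2$ and $4$, lie in $1+q\Z[[q]]$, and satisfy $P^2=Q(1+T)$. The only zero of $Q$ is a simple zero at the cusp $0$, and the only elliptic point is $T=-1$. The Fricke involution $w$ acts by $T\mapsto1/T$, $P\mapsto-P$ and $Q\mapsto QT$.

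We have $H=Q^d$ if $k=4d$, and $H=PQ^d$ if $k=4d+2$. Let $H'=P/H$. The weakly holomorphic forms of weights $k$ and $2-k$ are $H\,\C[T^{\pm1}]$ and $H'\,\C[T^{\pm1}]$ respectively, and
$$H|w=\pm HT^d,\qquad H'|w=\mp H'T^{-d}.$$
We define $T^s$ by the branch of $\log T$ which is real on the imaginary axis.

\begin{lemma}\label{bol}
There are polynomials $b_0,\dots,b_{2d}\in\Z[1/2][s]$ of degree at most $k-1$ such that
$$\theta^{k-1}(H'T^s)=H\sum_{j=0}^{2d}b_j(s)T^{s+j}.$$
They satisfy
\begin{enumerate}
\item $b_j(s)=-b_j(-s-j)=b_{2d-j}(s+j-d)$;
\item $b_0(s)=s^{k-1}$ and $b_{2d}(s)=(s+d)^{k-1}$;
\item the coefficient of $s^{k-1}$ in $\sum_jb_j(s)T^j$ is $(1+T)^{2d}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $T^s$ transforms by a character of $\Gamma_0(2)$. By Bol's identity $T^{-s}\theta^{k-1}(H'T^s)$ is therefore a weakly holomorphic form of weight $k$, and so it is $H$ times a Laurent polynomial $\sum b_j(s)T^j$. Its $q$-expansion lies in $s^{k-1}+q\Z[s][[q]]$ and has degree $k-1$ in $s$, with leading coefficient $H'P^{k-1}=H(1+T)^{2d}$. This gives the integrality, the vanishing of $b_j$ for $j<0$, the value of $b_0$, and (3).

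Applying $w$ gives $b_j(s)=-b_{2d-j}(-s-d)$, so that $b_j=0$ for $j>2d$. Since $HH'\,dq/q=dT/T$, we have
$$b_j(s)=\CT\big(H'T^{-s-j}\,\theta^{k-1}(H'T^s)\big).$$
As $k-1$ is odd, integration by parts gives $b_j(s)=-b_j(-s-j)$. The two symmetries together give (1), and hence the value of $b_{2d}$.
\end{proof}

\subsection{}
By a \emph{solution} we mean a function $u$, on a coset of $\Z$, such that
\begin{equation}\label{rec}
\sum_{j=0}^{2d}b_j(s)u(s+j)=0
\end{equation}
for all $s$ in the coset. We will also consider solutions $u:\Z\to\F_p$. Let $K(s)$ be the companion matrix, which takes $(u(s),\dots,u(s+2d-1))$ to $(u(s+1),\dots,u(s+2d))$.

Put $B(x,y)=b_{y-x+d}(x-d)$ for $|y-x|\leq d$, and $B(x,y)=0$ otherwise. Then \eqref{rec} reads $\sum_yB(x,y)u(y)=0$, and Lemma \ref{bol}(1) says that $B(x,y)=B(y,x)$. It follows that for any two solutions $u$, $u'$ the quantity
\begin{equation}\label{bracket}
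\sum_{x<s+d\leq y}B(x,y)\big(u(x)u'(y)-u(y)u'(x)\big)
\end{equation}
is independent of $s$. Indeed, with $c=s+d$, replacing $s$ by $s+1$ adds to it
$$u(c)\sum_yB(c,y)u'(y)-u'(c)\sum_yB(c,y)u(y)=0.$$
Now \eqref{bracket} is the standard symplectic pairing of $Y(u,s)$ and $Y(u',s)$, where
$$Y(u,s)=\Big(\big(u(s+i)\big)_{0\leq i<d}\ ,\ \Big(\sum_{y\geq s+d}B(s+i,y)u(y)\Big)_{0\leq i<d}\Big).$$
This vector is obtained from $(u(s),\dots,u(s+2d-1))$ by a triangular polynomial matrix of determinant $\prod_{i=0}^{d-1}(s+i)^{k-1}$. Hence
$$Y(u,s+1)=A(s)Y(u,s),\qquad A\in\Sp_{2d}\big(\Z[1/2][s,1/\delta(s)]\big),$$
where $\delta(s)=s(s+1)\cdots(s+d)$.

\begin{defn}
For $s\in a/N+\Z$, let $\Lambda_s\subset\Q^{2d}$ be the set of vectors $Y(u,s)$, where $u$ runs over the solutions $a/N+\Z\to\Q$ which vanish at $a/N+i$ for $0\leq i<d$.
\end{defn}

Thus $\Lambda_{a/N}=0\oplus\Q^d$ and $\Lambda_{s+1}=A(s)\Lambda_s$, so that every $\Lambda_s$ is Lagrangian. We use the same symbol for a primitive integral vector of Pl\"ucker coordinates of $\Lambda_s$. Iterating the recurrence $n$ times would bound its logarithmic height only by a multiple of $n\log n$, and it is essential for us to do better.

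\begin{lemma}\label{height}
If $n$ is large in terms of $k$ and $N$, then $\log\|\Lambda_s\|\ll n\log N$ for all $s=a/N-j$ with $1\leq j\leq n$.
\end{lemma}
\begin{proof}
Write $s_0=a/N$. For each $s'\in\{1-s_0,\dots,d-s_0\}$ consider the function
$$u_{s'}(s)=\CT\big(HT^s\,\theta^{1-k}(HT^{s'})\big),\qquad s\in s_0+\Z.$$
The left hand side of \eqref{rec} for $u_{s'}$ is $-\CT(PT^{s+s'})$, which is zero unless $s=-s'$. So \eqref{rec} holds for $s\leq s_0-d-1$, and the restriction of $u_{s'}$ to $s\leq s_0+d-1$ extends to a solution. It vanishes for $s>-s'$ and not for $s=-s'$. These $d$ solutions are therefore a basis of the space used to define $\Lambda_s$. The points with $j<d$ have height $O(1)$, so it is enough to bound the sizes and a common denominator of the numbers $u_{s'}(s)$ with $s\geq s_0-n$.

Let $\omega=t/q=\prod(1+q^i)^{24}$. If $\nu=-s-s'$, so that $\nu\leq n$, then
$$u_{s'}(s)=64^{-\nu}\sum_{i=0}^{\nu}\frac{[q^{\nu-i}](H\omega^s)\cdot[q^i](H\omega^{s'})}{(i+s')^{k-1}}.$$
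Cauchy's estimate on $|q|=1/2$ gives $\log|u_{s'}(s)|\ll n$. Since $N^{2i}\binom{z}{i}\in\Z$ for $z\in\frac1N\Z$, a common denominator is $64^nN^{2n}L^{k-1}$, where $L$ is the least common multiple of the integers $N(s'+i)$ for $0\leq i\leq n$.

These integers are prime to $N$, and any prime power $l^e$ prime to $N$ divides at least $\lfloor n/l^e\rfloor$ of them. The part of $n!$ prime to $N$ is at least $n!/N^n$, and so
$$L\leq\lcm(1,\dots,n)\,\frac{N^n}{n!}\prod_{i=0}^nN(s'+i).$$
Thus $\log L\ll n\log N$, as required.
\end{proof}

\subsection{}
Let $Y_N$ be the finite \'etale cover of the stack $Y_0(2)$ defined by $z^N=T$. Its coarse space is the $z$-line $\Gm$, and $\mu_N$ acts on it. Let $\mathcal V$ be the $(k-2)$nd symmetric power of the relative $l$-adic $H^1$ of the universal elliptic curve. We let $V_N$ be the part of $H^1_c(Y_{N,\Qbar},\mathcal V)$ on which $\mu_N$ acts through faithful characters, and $V_\chi$ the eigenspace of such a character $\chi$.

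As $\chi$ is ramified at both cusps, $V_\chi$ is parabolic cohomology, and it is pure of weight $k-1$. For each $a$ the forms $HT^{a/N+i}$, $0\leq i<d$, are a basis of the cusp forms with the corresponding character. By the Eichler--Shimura isomorphism $V_\chi$ has Hodge types $(k-1,0)$ and $(0,k-1)$, each with multiplicity $d$.

\section{Reduction modulo $p$}\label{modp}
\subsection{}
Let $\Ha$ be the Hasse invariant in characteristic $p$. It has weight $p-1$ and $q$-expansion $1$, it does not vanish at the cusps, and its zeros on the stack $Y_0(2)$ are simple (section 12.4 of \cite{km}). Put
$$R=\Ha^{k-2}(H')^{p-1}.$$
This has weight $0$, so it is a polynomial $\sum R_\nu T^\nu\in\F_p[T]$. It has constant term $1$ and degree $d(p-1)$. Its roots have multiplicity at most $\max(k-2,(k+p-3)/2)$, which is less than $p$. We put $R_\nu=0$ for all other $\nu$.

\begin{lemma}\label{conjugate}
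The functions $u_j(s)=R_{pj-s}$, for $1\leq j\leq d$, are solutions $\Z\to\F_p$. For $1\leq r\leq p-d-1$ the vectors $Y(u_j,r)$ are a basis of a Lagrangian subspace $C_r\subset\F_p^{2d}$.
\end{lemma}
\begin{proof}
Let $S=\sum S_\nu T^\nu\in\F_p[T^{\pm1}]$. By Lemma \ref{bol}(1), the function $s\mapsto S_{-s}$ is a solution if and only if $\theta^{k-1}(H'S)=0$, that is, if and only if $H'S\in\F_p((q^p))$. This holds for $S=T^{-pj}R$, because $H'R$ has $q$-expansion $(H')^p$. So the $u_j$ are solutions.

Conversely, if it holds for $S$ then $S/R\in\F_p(T^p)$. The poles of $S/R$ on $\Gm$ have order less than $p$, so there are none. It follows that the support of a nonzero finitely supported solution has diameter at least $d(p-1)$.

Suppose now that $u=\sum\gamma_ju_j$ satisfies $Y(u,r)=0$. Then $u$ vanishes on $[r,r+2d-1]$. Both $b_0(s)$ and $b_{2d}(s)$ are units for $1\leq s\leq p-d-1$, so $u$ vanishes on $[1,p+d-1]$. The parts of $u$ on the two sides of this gap are then separately solutions. They are supported on $[p-d(p-1),0]$ and $[p+d,pd]$, each of diameter $d(p-1)-p$, so both are zero. Hence $R\sum\gamma_jT^{-pj}=0$ and all the $\gamma_j$ vanish.

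Finally, \eqref{bracket} vanishes for finitely supported solutions, so $C_r$ is isotropic.
\end{proof}

\begin{defn}
Let $r$ be the integer with $0<r<p$ and $r\equiv a/N\pmod p$. We put
$$M_a=\big(u_j(r+i)\big)_{1\leq j\leq d,\ 0\leq i<d},$$
and we say that $a$ is \emph{singular} at $p$ if $\det M_a=0$. Let $\beta(p)$ be the number of singular $a$.
\end{defn}

\begin{lemma}\label{propagate}
Let $n\geq1$. For all but at most $Nn/p$ of the singular $a$, the following holds. For every $s=a/N-j$ with $0\leq j\leq n$, the residue $r$ of $s$ modulo $p$ lies in $[1,p-d-1]$, and the reduction of $\Lambda_s$ meets $C_r$ nontrivially.
\end{lemma}
\begin{proof}
Discard $a$ if $p$ divides $a+Ni$ for some $-n\leq i\leq d$. Since $p$ is large, such an integer $a+Ni$ is a negative multiple of $p$ greater than $-Nn$, and it determines $a$. So we have discarded at most $Nn/p$ values of $a$.

For the others, $\delta(s)$ is a $p$-adic unit at each of the points $s$ in question. The residues are therefore consecutive integers in $[1,p-d-1]$, and $A(s)\in\Sp_{2d}(\Z_{(p)})$. At $s=a/N$, singularity says precisely that $C_r$ meets $0\oplus\F_p^d$. The result follows by descending induction on $s$, since $\Lambda_{s+1}=A(s)\Lambda_s$ and $C_{r+1}=A(r)C_r$.
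\end{proof}

\subsection{}
We now relate $\beta(p)$ to ordinarity. Let $\lambda(N)$ be the exponent of $(\Z/N\Z)^\times$, and let $h(p)$ be the number of eigenvalues of $\Frob_p$ on $V_N$ which are $p$-adic units.

\begin{prop}\label{units}
The kernel of $U_p$ on $S_N$ modulo $p$ has dimension at most $d\beta(p)$, and
$$dm-d\lambda(N)\beta(p)\leq h(p)\leq dm.$$
\end{prop}
\begin{proof}
Let $\psi$ be the linear operator on $\F_p[z]$ which sends $z^y$ to $z^{y/p}$ if $p|y$, and to $0$ otherwise. The operator $\Psi(\phi)=\psi(R(z^N)\phi)$ preserves the polynomials of degree at most $Nd$. Let $\Psi_N$ be its restriction to the span of the $z^y$ with $(y,N)=1$.

Choose $0<a'<N$ with $pa'\equiv a\pmod N$. Then $r=p-(pa'-a)/N$ is the residue of $a/N$, and
$$\Psi(z^{a+Ni})=\sum_{j=1}^dR_{pj-r-i}\,z^{a'+N(j-1)}.$$
So $\Psi_N$ permutes the classes $a$ by $a\mapsto a'$, with blocks $M_a$. Its kernel has dimension at most $d\beta(p)$. It is invertible on every cycle containing no singular class, and cycles have length at most $\lambda(N)$. It therefore has at least $dm-d\lambda(N)\beta(p)$ nonzero eigenvalues.

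The operator $U_p$ is the Cartier operator on differentials $\phi\,dq/q$. As $q$-expansions we have $H\,dq/q=(H')^{-p}R\,dt/t$. Hence the blocks of $U_p$ in the basis $Ht^{x/N}$ are the $M_a$, with rows and columns rescaled by powers of $64$. This gives the first assertion.

Let $p^e$ be a power of $p$, and let $z\in\F_{p^e}^\times$. We claim that the trace of Frobenius at $z$, on the direct image of $\mathcal V$ on the coarse space, is an integer congruent modulo $p$ to the norm of $R(z^N)$ from $\F_{p^e}$ to $\F_p$.

The Frobenius trace of an elliptic curve is congruent to the norm of its Hasse invariant. Away from $T=-1$ the norm of $(H')^{p-1}$ is $1$, and the claim follows. At $T=-1$ the stalk consists of the $\mu_4$-invariants. If $k\equiv2\pmod4$, these contain the two extreme weight vectors and $H'$ does not vanish, so the same argument applies. If $4|k$ they contain neither and $H'$ vanishes, so both sides are zero.

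Only $H^1_c$ is nonzero, so the Lefschetz formula shows that the trace of $\Frob_p^e$ on $H^1_c(Y_N,\mathcal V)$ is an integer congruent to
$$-\sum_{z\in\F_{p^e}^\times}\prod_{i<e}R(z^{Np^i})=\sum_{y=0}^{Nd}\,[z^{y(p^e-1)}]\prod_{i<e}R(z^{Np^i})=\operatorname{tr}\Psi^e.$$
By M\"obius inversion over the divisors of $N$, the trace of $\Frob_p^e$ on $V_N$ is congruent to $\operatorname{tr}\Psi_N^e$. Since $p>\dim V_N$, Newton's identities give
$$\det(1-X\Frob_p|V_N)\equiv\det(1-X\Psi_N)\pmod p.$$
So $h(p)$ is the number of nonzero eigenvalues of $\Psi_N$.
\end{proof}

\section{The difference Galois group}\label{galois}
\subsection{}
Let $G\subset\Sp_{2d}(\C)$ be the Galois group of the system $Y(s+1)=A(s)Y(s)$ over $\C(s)$. This system is equivalent to the one with matrix $K(s)$. We need the following facts from Chapter 1 of \cite{vdps}.
\begin{itemize}
\item The tensor category of difference modules generated by the system is equivalent to the category of representations of $G$.
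\item The group $G/G^0$ is cyclic, and a nontrivial character of it corresponds to an equation $y(s+1)=\zeta y(s)$ with $\zeta\neq1$ a root of unity.
\item There is a matrix $Z\in\GL_{2d}(\C(s))$ with $Z(s+1)^{-1}K(s)Z(s)\in G(\C(s))$.
\end{itemize}
We also need Kostant's theorem that an irreducible semisimple subalgebra of $\mathfrak{gl}_n(\C)$ which contains $\operatorname{diag}(1,0,\dots,0,-1)$ is $\mathfrak{sl}_n$, $\mathfrak{so}_n$ or $\mathfrak{sp}_n$ (Theorem 1.2 of \cite{katzesde}).

\begin{prop}\label{big}
We have $G=\Sp_{2d}(\C)$.
\end{prop}
\begin{proof}
We first show that $G$ is irreducible. Let $\mathcal D$ be the ring of differential operators on $\Gm$, and identify $s$ with $-T\,d/dT$. Then $Ts=(s+1)T$, so that $\mathcal M\mapsto\C(s)\otimes_{\C[s]}\mathcal M$ is an exact functor from holonomic $\mathcal D$-modules to difference modules. Being a localisation, it takes a simple module to a simple module or to zero. The dimension of the image of $\mathcal M$ is the Euler characteristic of $\mathcal M$ on $\Gm$ (see \cite{ls}).

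Our recurrence corresponds to $\mathcal M=\mathcal D/\mathcal D\mathcal L$, where $\mathcal L=\sum b_j(s)T^j$. By Lemma \ref{bol}(1) we have $\mathcal L\phi=-H^{-1}\theta^{k-1}(H'\phi)$. The solutions of this equation are spanned by the functions $\tau^i/H'$ with $0\leq i\leq k-2$. So it has regular singularities, and its monodromy is the irreducible representation $\Sym^{k-2}$ of $\Gamma_0(2)$.

Hence $\mathcal M$ has a composition factor $\mathcal M_0$ which is the middle extension of this connection. By the Euler--Poincar\'e formula, the Euler characteristic of $\mathcal M_0$ is the codimension of the invariants of the local monodromy at $T=-1$. That monodromy is $\Sym^{k-2}$ of an element of order $4$, and the codimension is $2d$. As this is the order of the recurrence, $\mathcal M$ and $\mathcal M_0$ give the same difference module, which is therefore simple.

Next suppose that $G^0$ is reducible. Since $G/G^0$ is cyclic, the standard representation is then isomorphic to its twist by a nontrivial character of $G/G^0$. So there is an invertible rational matrix $W$ with $W(s+1)K(s)=\zeta K(s)W(s)$ and $\zeta\neq1$. By Lemma \ref{bol}(3), $K(s)$ tends as $s\to\infty$ to a matrix $K_\infty$ whose only eigenvalue is $-1$. The leading coefficient $W_0\neq0$ of $W$ at infinity satisfies $W_0K_\infty=\zeta K_\infty W_0$. This is impossible, because $K_\infty$ and $\zeta K_\infty$ have no common eigenvalue. Thus $G^0$ is irreducible, and as it lies in $\Sp_{2d}$ it is semisimple.

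Now let $M$ be a large integer, and consider the elementary divisors over $\C[[s]]$ of
$$\Pi=K(s+M)K(s+M-1)\cdots K(s-M).$$
By Lemma \ref{bol}(2), every factor lies in $\GL_{2d}(\C[[s]])$ except $K(s)$ and $K(s-d)$. These have exponents $(k-1,0,\dots,0)$ and $(0,\dots,0,1-k)$ respectively. So $\Pi$ has exponents $(c,0,\dots,0,-c)$ for some $c\geq0$.

To see that $c>0$, take the solution $u$ on $s+\Z$ whose values at $s-d,\dots,s+d-1$ are $1,0,\dots,0$. It is integral at all earlier points. If $c=0$ it would be integral at all sufficiently late points, and hence, running \eqref{rec} backwards, at $s+j$ for all $j\geq1$. But $u(s+d)=-(s-d)^{k-1}/s^{k-1}$ is not integral.

For large $M$ the matrices $Z(s+M+1)$ and $Z(s-M)$ lie in $\GL_{2d}(\C[[s]])$. So $G(\C((s)))$ contains an element with the same exponents as $\Pi$. By the Cartan decomposition, $G^0$ has a cocharacter with weights $(c,0,\dots,0,-c)$. Kostant's theorem now applies, and since $G^0\subset\Sp_{2d}$ the only possibility is $G^0=\Sp_{2d}$.
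\end{proof}

\section{A determinant}\label{determinant}
\subsection{}
Put $J=\lceil m^{1/(f+1)}\rceil$, $\rho=\rho_J$ and $\rho'=\rho_J-\rho_{J-1}$, so that
\begin{equation}\label{sizes}
m\asymp J^{f+1},\qquad\rho\asymp J^f,\qquad\rho'\asymp J^{f-1}.
\end{equation}
Let $\Sigma_n$ be the set of the $mn$ numbers $a/N-j$ with $1\leq j\leq n$. These are the numbers $-x/N$ with $1\leq x\leq Nn$ and $(x,N)=1$.

\begin{lemma}\label{zero}
Let $\Phi\in\C[s]\otimes\mathcal R_J$ be nonzero, of degree less than $D$ in $s$. If $\Phi(s,\Lambda_s)=0$ for all $s\in\Sigma_n$, then $\rho D\geq mn-O(1)$.
\end{lemma}
\begin{proof}
Make $\C(s)\otimes\mathcal R_J$ into a difference module by the operator
$$\Phi(s,\Lambda)\mapsto\Phi(s+1,A(s)\Lambda).$$
It is simple, by Proposition \ref{big} and the irreducibility of $\mathcal R_J$. So the first $\rho$ iterates $\Phi_0=\Phi,\Phi_1,\dots,\Phi_{\rho-1}$ are linearly independent over $\C(s)$, and their determinant $W(s)$ in a basis of $\mathcal R_J$ is nonzero. After multiplication by a polynomial which is independent of $\Phi$ and has only integer roots, $W$ becomes a polynomial of degree at most $\rho D+O(1)$.

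If $s=a/N-j$ with $\rho\leq j\leq n$, then $\Phi_i(s,\Lambda_s)$ is a multiple of $\Phi(s+i,\Lambda_{s+i})=0$ for each $i<\rho$. Evaluation at $\Lambda_s$ is a nonzero functional on $\mathcal R_J$, so $W(s)=0$. Hence $m(n-\rho)\leq\rho D+O(1)$.
\end{proof}

\begin{thm}\label{estimate}
Let $\kappa=1/(d^2+d+2)$. Then $\mean\,(\beta/m)\ll m^{-\kappa}\log N$.
\end{thm}
\begin{proof}
Note that $J^{-1/2}\asymp m^{-\kappa}$. We may assume that $J$ is large in terms of $k$, since otherwise there is nothing to prove. Fix $N$, let $X\to\infty$, and put
$$n=\lfloor XJ^{-3/2}\rfloor.$$
By Lemma \ref{zero} we can choose an integer $D$ with $mn-O(1)\leq\rho D\leq mn$ such that no nonzero $\Phi$ of degree less than $D$ vanishes at $(s,\Lambda_s)$ for all $s\in\Sigma_n$. By \eqref{sizes} we have $D\asymp XJ^{-1/2}$, and in particular $D<X/2$.

Choose monomials $\phi_1,\dots,\phi_\rho$ in the Pl\"ucker coordinates which form a basis of $\mathcal R_J$. Consider the integer matrix with one row for each $s=-x/N\in\Sigma_n$, and with entries
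$$\binom xi\,\phi_j(\Lambda_s),\qquad0\leq i<D,\quad1\leq j\leq\rho.$$
Its columns are independent, by the choice of $D$. Deleting $O(1)$ rows, we obtain a square matrix whose determinant $\mathcal W$ is a nonzero integer. We have $\binom xi\leq(eNn/D)^D$ and $Nn/D\ll N$. Together with Lemma \ref{height} this gives
\begin{equation}\label{upper}
\log|\mathcal W|\ll mn\,(D+Jn)\log N\ll mnX\,J^{-1/2}\log N.
\end{equation}

Now let $X/2<p\leq X$. Call a row \emph{special} if its class $a$ is singular and satisfies the conclusion of Lemma \ref{propagate}. The square matrix has at least $n(\beta(p)-Nn/p)-O(1)$ special rows.

Consider the special rows for which $s$ has a given residue $r$ modulo $p$. Because $p>D$, the vector $\big(\binom xi\big)_{i<D}$ is the same modulo $p$ for all of them. Moreover all their $\Lambda_s$ reduce into the locus of subspaces which meet $C_r$. This locus is a hyperplane section of $\LG_{\F_p}$, and it is a proper one because the Lagrangian $C_r$ has a Lagrangian complement. As $p$ is large, $\LG_{\F_p}$ has the same Hilbert function as $\LG_\C$, and so the forms of degree $J$ on the section span a space of dimension at most $\rho'$. These rows therefore have rank at most $\rho'$ modulo $p$.

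Summing over $r$, the special rows have rank at most $p\rho'$ modulo $p$. Consequently
\begin{equation}\label{lower}
v_p(\mathcal W)\geq n\beta(p)-\frac{Nn^2}{p}-p\rho'-O(1).
\end{equation}
By \eqref{sizes} and the bound $N/m\ll\log N$, we have
$$\frac{Nn^2}{p}\ll mnJ^{-3/2}\log N,\qquad p\rho'\ll mnJ^{-1/2}.$$
Multiply \eqref{lower} by $\log p$, sum over $p$, and compare with \eqref{upper}. After dividing by $mn$ we find that
$$\sum_{X/2<p\leq X}\frac{\beta(p)}m\log p\ll XJ^{-1/2}\log N$$
for all large $X$. The theorem follows on summing over dyadic ranges.
\end{proof}

\section{Potential automorphy}\label{potential}
\subsection{}
In this section $k=4$ or $6$, so that $d=1$ and each $V_\chi$ has dimension $2$. Let $E=\Q(\zeta_N)$, with maximal totally real subfield $F$.

The Fricke involution lifts to $Y_N$ over $\Q$ by $z\mapsto1/z$. Combining it with the universal $2$-isogeny and dividing by $2^{k/2-1}$, we obtain an involution $w$ of $V_N$. It commutes with $\Gal(\Qbar/\Q)$ and interchanges $V_\chi$ and $V_{\chi^{-1}}$. So
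$$r_\chi=(V_\chi\oplus V_{\chi^{-1}})^{w=1}$$
is a two-dimensional representation of $\Gal(\Qbar/F)$, whose restriction to $\Gal(\Qbar/E)$ is $V_\chi$.

\begin{prop}\label{hilbert}
There are a totally real extension $F'/F$ and a Hilbert newform $g$ of parallel weight $k$ over $F'$ with the following property. For all large $p$ and all primes $v|p$ of $F'$, the proportion of the embeddings $\sigma$ of the Hecke field into $\Qbar_p$ for which $\sigma(a_v(g))$ is a unit is $h(p)/m$.
\end{prop}
\begin{proof}
Fix $\chi$. By Theorem 5.4.1 of \cite{blggt}, a weakly compatible system of rank $2$ over a totally real field which is irreducible, totally odd and regular becomes automorphic over a finite totally real extension. We check these hypotheses for $r_\chi$.

By the Lefschetz formula, the trace on $V_N$ of a Frobenius element composed with an element of $\mu_N\rtimes\langle w\rangle$ is a rational number independent of $l$; the local terms are traces of isogenies of elliptic curves. Hence the characteristic polynomials of Frobenius on $r_\chi$ have coefficients in $F$ and are independent of $l$. Furthermore, the automorphism $\zeta_N\mapsto\zeta_N^b$ carries them to those of $r_{\chi^b}$.

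The space $V_N$ is cut out by algebraic correspondences from the interior cohomology of the $(k-2)$-fold fibre power of the universal elliptic curve over a finite cover of $Y_N$, and $\mu_N$ and $w$ act through correspondences. By the $p$-adic comparison theorems $r_\chi$ is de Rham, and crystalline for large $l$, and its Hodge--Tate weights are given by its Hodge types. For every $\chi$ these are $(k-1,0)$ and $(0,k-1)$, once each. So the system is regular, with weights $\{0,k-1\}$ at every embedding of $F$.

The system is totally odd, because each complex conjugation interchanges the two Hodge lines. Finally, a one-dimensional subrepresentation would be a de Rham character of a totally real field, and so would have even motivic weight, whereas $r_\chi$ is pure of odd weight $k-1$. So the system is irreducible.

We obtain $F'$ and $g$ with $a_v(g)=\operatorname{tr}r_\chi(\Frob_v)$ for almost all $v$. The determinant of $r_\chi(\Frob_v)$ is a root of unity times $(\mathbf Nv)^{k-1}$. So under any $p$-adic embedding at most one eigenvalue is a unit, and there is one exactly when $a_v(g)$ is a unit. Over $EF'$ the representation $V_N$ is the sum of the $m$ conjugates $r_{\chi^b}$. Counting the unit eigenvalues of a suitable power of $\Frob_v$ gives the result.
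\end{proof}

\section{Ordinary primes}\label{ordinary}
\subsection{}
We return to an arbitrary even weight $k\geq4$, and recall that $\kappa=1/(d^2+d+2)$.

\begin{thm}\label{main}
For all $N\geq3$ we have
$$\mean\left(\frac{\dim\ker(U_p\,|\,S_N\bmod p)}{d\varphi(N)}\right)\ll\frac{\log N}{\varphi(N)^\kappa}$$
and
$$\mean\left(1-\frac{h(p)}{d\varphi(N)}\right)\ll\frac{\lambda(N)\log N}{\varphi(N)^\kappa}.$$
The first bound tends to $0$ as $N\to\infty$, and the second tends to $0$ along an infinite sequence of $N$.
\end{thm}
\begin{proof}
The inequalities follow from Proposition \ref{units} and Theorem \ref{estimate}. For the last assertion we use Theorem 1 of \cite{eps}: there is an absolute constant $c$ such that $\lambda(N)<(\log N)^{c\log\log\log N}$ for infinitely many $N$.
\end{proof}

If $\psi\geq0$ and $\mean\,\psi<\epsilon^2$, then $\psi(p)\leq\epsilon$ on a set of lower density greater than $1-\epsilon$. So Theorem \ref{main} implies the first theorem of the introduction.

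\begin{corollary}
The second theorem of the introduction holds.
\end{corollary}
\begin{proof}
We may assume that $\epsilon<1/4$. Choose $N$ with $\mean(1-h/m)<\epsilon^2$, and apply Proposition \ref{hilbert}. It remains only to see that $g$ does not have CM.

Suppose that it has CM by $L/F'$. Each conjugate $\sigma g$ comes from a Hecke character of $L$, whose infinity type is $k-1$ times a CM type $\Theta_\sigma$. Fix an embedding $\Qbar\hookrightarrow\Qbar_p$, so that each $\iota\in\Theta_\sigma$ determines a prime $v$ of $F'$. If $\sigma(a_v(g))$ is a unit, then the factorisation of the values of the Hecke character shows that $\Frob_p\circ\iota\in\Theta_\sigma$.

Let $c$ be complex conjugation. For any $\gamma\in\Gal(\Qbar/\Q)$, exactly one of $\gamma\iota$ and $c\gamma\iota$ lies in $\Theta_\sigma$. Averaging over $\sigma$ and $\iota$ and applying the Chebotarev density theorem, we find that $\mean(h/m)\leq1/2$. This contradicts the choice of $N$.
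\end{proof}

Finally, we note that the forms $Ht^s$ with $s\in\Z$ and $0<s<d$ span $S_k(\Gamma_0(2))$, so that our family passes through every eigenform of level one, and in particular through $\Delta$. In weight $4$ it also passes through the CM form $\eta^8$, at $s=1/3$. Some exceptional members are therefore unavoidable. Theorem \ref{estimate} shows that they are rare, but it does not say which they are.

\end{document}
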